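# The large complex structure limit is an ordinary limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** Stienstra proved that if a smooth projective family is ordinary at all primes up to $n$, then its conjugate filtration modulo $n$ is horizontal, opposite to the Hodge filtration, and of Hodge–Tate type. He expected the hypothesis to hold near a large complex structure limit of Calabi–Yau threefolds. We prove this for Hodge–Tate limits in any dimension and any number of variables. We also show that the conjugate filtrations modulo all $n$ are the reductions of one integral filtration, the monodromy weight filtration. No model of the degenerate fibre is assumed, and small primes are allowed.

## 1. Results

Let $X/A$ be smooth and proper. The *conjugate filtration modulo $n$* is
$$C_k(n)=\operatorname{im}\big(\mathbb H^m(\tau_{\le k}(\Omega^\bullet_{X/A}/n))\to \mathbb H^m(\Omega^\bullet_{X/A}/n)\big).$$
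Put $Z_n\Omega^k=\{\omega: d\omega\in n\Omega^{k+1}\}$. Stienstra's ordinariness condition is

$(\mathrm O_{n,k})$: the map $H^j(X,Z_n\Omega^k)\to H^j(X,\Omega^k)$ is bijective for all $j$.

The main theorem of [St] assumes that $2$ is invertible and that $(\mathrm O_{p,k})$ holds for all $k$ and all primes $p\le n$. It concludes that $C_\bullet(n)$ is horizontal and opposite to the Hodge filtration $F^\bullet$, and that a divided Frobenius is invertible modulo each such $p$ on the graded pieces. The locus where the hypothesis holds for all $p$ is the *ordinary limit set*.

### Setting

Let $K$ be a number field and let $O=\mathcal O_K[1/M]$ be étale over $\mathbb Z$. Let $B$ be an étale $O[t_1,\dots,t_r]$-algebra with an $O$-point lying over $t=0$, and put $A=B[1/t_1\cdots t_r]$. The basic example is
$$A=\mathbb Z[1/M][t_1,\dots,t_r]\big[1/(t_1\cdots t_r\Delta)\big],\qquad \Delta(0)\in\mathbb Z[1/M]^\times .$$
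For a ring $\Gamma$ write $\Gamma((t))=\Gamma[[t_1,\dots,t_r]][1/t_1\cdots t_r]$. The $O$-point gives a map $A\to R:=O((t))$.

Let $X/A$ be smooth and projective of relative dimension $d\ge1$, with geometrically connected fibres. As in [St], assume that all $H^j(X,\Omega^i_{X/A})$ are free. The Hodge spectral sequence then degenerates, and Hodge and de Rham cohomology commute with base change. Assume that the complex monodromy around each $t_j=0$ is unipotent. This can always be arranged by extracting roots of the $t_j$, without changing $O$.

Fix $m$ and put $H=H^m_{dR}(X/A)$. Deligne's canonical extension gives an identification
$$H\otimes K((t))=V\otimes_K K((t)),\qquad \nabla=d+\sum N_j\,dt_j/t_j,$$
with commuting nilpotent $N_j$. The Hodge filtration extends to direct summands of $V\otimes K[[t]]$. The monodromy filtration $W_\bullet$ of $\sum a_jN_j$, centred at $m$, does not depend on the numbers $a_j>0$. The triple $(V,W,F)$ underlies the limit mixed Hodge structure, whose Hodge numbers satisfy $h^{a,b}=h^{b,a}=h^{m-b,m-a}$ [Sc, CK].

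**Definition.** An integer $k$ is a *cut* of $H^m$ if $h^{a,b}=0$ whenever $a\le k<b$.

The limit is Hodge–Tate exactly when every integer is a cut. Being a cut is a condition on the complex family alone. For a cut $k$, put
$$U_k=H_R\cap\big(W_{2k}\otimes K((t))\big),$$
a horizontal submodule of $H_R=H\otimes_AR$.

**Theorem A.** *Let $k$ be a cut of $H^m$.*

1. *$H_R=U_k\oplus F^{k+1}H_R$, and $U_k$ spans $W_{2k}\otimes K((t))$.*
2. *For every prime $p$, the conjugate filtration of $X_R$ satisfies $C_k(p)=U_k/p$.*
3. *If $k$ is a cut in every degree $m$, then for every $n\ge1$ the family $X_R$ satisfies $(\mathrm O_{n,k})$, and $C_k(n)=U_k/n$.*
4. *If $k-1$ is also a cut of $H^m$, then $U_k/U_{k-1}=\Lambda_k\otimes_OR$, where the module $\Lambda_k$ of horizontal sections is free over $O$. For every $p\nmid M$, the crystalline Frobenius acts on $\Lambda_k\otimes\mathbb Z_p$ as $p^k$ times a semilinear bijection.*

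Following Morrison [Mo], call $t=0$ a *large complex structure limit* of a Calabi–Yau family if $r=h^{d-1,1}$ and, in degree $d$, the following hold: $\dim W_0=\dim W_1=1$, $\dim W_2=r+1$, and the $N_j$ form a basis of $\operatorname{Hom}(W_2/W_0,W_0)$.

**Corollary B.** *Suppose the limit is Hodge–Tate in every degree. This holds at a large complex structure limit of Calabi–Yau threefolds with $h^{1,0}=h^{2,0}=0$. Then $\operatorname{Spec}R$ maps into the ordinary limit set, and $C_\bullet(n)=U_\bullet/n$ for all $n$. Moreover*
$$H_R=\bigoplus_k (U_k\cap F^k)\cong\bigoplus_k\Lambda_k\otimes R,\qquad \nabla=d+\sum_j\eta_j\frac{dt_j}{t_j},$$
*with $\eta_j\in\bigoplus_k\operatorname{Hom}(\Lambda_k,\Lambda_{k-1})\otimes O[[t]]$.*

This proves the expectation stated at the end of the introduction of [St].

At a large complex structure limit, choose a basis $e_0$ of $W_0$ and vectors $v_j\in W_2\cap F^1V$ with $N_iv_j=\delta_{ij}e_0$. There are unique $\tau_j\in K[[t]]$ with $v_j+\tau_je_0\in F^1$, and $\tau_j(0)=0$. The normalized *mirror map* is $q_j=t_j\exp\tau_j$; see [De].

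**Corollary C.** *Take $m=d$.*

1. *Suppose that $H^0(X,\Omega^d)=A\omega$ has rank one and $(\sum N_j)^d\neq0$. Then the holomorphic period $\varpi$ of $\omega$, normalized to have leading coefficient $1$, lies in $R^\times$. If $K=\mathbb Q$, the Hasse invariant satisfies $\mathrm{HW}_p(\omega)\,\varpi^{p-1}\equiv\pm1 \pmod p$ for every $p\nmid M$.*
2. *At a large complex structure limit, $q_j^e\in O[[t]]$ for every $e\ge1$ such that $e\operatorname{Hom}(\Lambda_1,\Lambda_0)\subset\sum ON_j$. One may take $e=1$ if the Kodaira–Spencer map $H^{d-1}(\Omega^1)\to H^d(\mathcal O)\otimes\Omega^1_{A/O}$ is bijective.*

**Sharpness.** Generic good reduction modulo $p$ would not suffice. Consider
$$y^2+xy=x^3-36ux-u,\qquad u=t/(13-1723t).$$
This curve has discriminant $u(1+1728u)^2$ and $j=5+13/t$. It fits our setting with $M=13$ and has a Hodge–Tate limit. Modulo $13$ it is smooth for $t\ne0$, but it is supersingular, since $j=5$.

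### Previous work and what is new

The best earlier results that I know need an integral model of the degeneration, assume an integral Frobenius structure, or treat special families.

- Illusie [Il2] proves generic ordinariness from a semistable degeneration with ordinary strata. Qian [Qi] proves ordinariness of Dwork motives near the maximally unipotent point.
- Following [KSV], Vologodsky [Vo] treats one-parameter Calabi–Yau families with a semistable extension over $\mathbb Z[1/M]$, with small primes inverted. His Fontaine–Laffaille argument uses $p>d+1$. He obtains integrality of the mirror map and of instanton numbers, granting a compatibility of motivic vanishing cycles.
- Yu [Yu] starts from an ordinary logarithmic crystal. Beukers–Vlasenko [BV] and Vargas-Montoya [VM] start from an integral Frobenius structure, which [BV] constructs for certain hypersurface families.
- Cao–Elmi–Movasati [CEM] state the congruence in Corollary C(1) as the second part of their Conjecture 2 (2026). They describe $p$-integrality of the mirror map as open in general.

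For all but an unspecified finite set of primes, one can spread out a semistable model and use logarithmic methods. Theorem A holds at **every** prime not inverted in $O$, including $2$ and $3$, with no such model. It identifies the conjugate filtration modulo every integer, and it applies to partial degenerations. I make no claim about instanton numbers, or about the constant relating $q_j$ to its Betti normalization.

The main new step is §5, Step 5. It proves that $W$ and $F$ are opposite at every point of the punctured $p$-adic disc, by comparing the family with the Tate curve in Hyodo–Kato cohomology.

## 2. Quoted results

Put
$$h^i=\operatorname{rank}H^{m-i}(\Omega^i),\qquad x_k=\sum_{i\le k}h^i,\qquad y_k=\sum_{i\le k}ih^i .$$
The *Hodge polygon* joins the points $(x_k,y_k)$.

**(Q1)** [Ka1, 2.3.2]. Consider a smooth proper scheme over an $\mathbb F_p$-algebra, with free Hodge cohomology and degenerate Hodge spectral sequence. Its conjugate spectral sequence degenerates. Thus $\mathbb H^m(\tau_{\le k}\Omega^\bullet)=C_k(p)$ is a direct summand of rank $x_k$, compatible with base change.

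**(Q2)** (Mazur, Ogus [BO, 8.26]; Katz [Ka3, 1.6.1]). Let $Y$ be smooth and proper over the Witt ring of a perfect field, with free Hodge cohomology. Let $\Phi$ be the Frobenius of $\mathsf M=H^m_{dR}(Y)$.

- The crystal $\mathsf M$ has the above Hodge polygon. Its Newton polygon lies on or above it, with the same endpoints.
- Modulo $p$, the module $F^{k+1}$ is the image of $\Phi^{-1}(p^{k+1}\mathsf M)$, and $C_k(p)$ is the image of $\mathsf M\cap p^{-k}\Phi \mathsf M$.
- If the Newton polygon contains $(x_k,y_k)$, there is a $\Phi$-stable decomposition $\mathsf M=\mathsf M'\oplus \mathsf M''$ with $\operatorname{rank}\mathsf M'=x_k$, $\ p^k\mathsf M'\subset\Phi \mathsf M'$ and $\Phi \mathsf M''\subset p^{k+1}\mathsf M''$.

**(Q3)** (Berthelot [Be, Théorème 5]; see [La, §3] for the comparison of Frobenius maps). Consider a smooth proper family over a smooth affine $W(\kappa)$-scheme, with $\kappa$ finite. Its de Rham cohomology defines an overconvergent $F$-isocrystal. In particular, given a Frobenius lift on the weak completion of the base, the crystalline Frobenius is defined over that weak completion with $p$ inverted.

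**(Q4)** (Dwork, Christol; [Ke, Theorems 17.2.1 and 13.7.1]). Consider a logarithmic connection over $W(\kappa)[[s]][1/p]$ with nilpotent residue, which has a Frobenius structure over the bounded Robba ring. The formal gauge transformation to its constant form converges on $|s|<1$, and so does its inverse.

**(Q5)** (Colmez–Nizioł [CN1, Theorem 1.1, Proposition 5.12], [CN2], [CN3]). A quasi-compact smooth dagger variety $Y$ over $\mathbb C_p$ has Hyodo–Kato cohomology groups, which are finite-dimensional $(\varphi,N_{HK})$-modules over $\mathbb Q_p^{nr}$. There is an isomorphism $H^*_{HK}(Y)\otimes\mathbb C_p\cong H^*_{dR}(Y)$. These structures are functorial and compatible with products.

If $Y$ comes from a smooth projective variety over a finite extension of $\mathbb Q_p$, these modules are weakly admissible for the Hodge filtration. That is, on each $(\varphi,N_{HK})$-submodule the sum of the Hodge weights is at most the sum of the slopes, with equality for the whole module. In particular, the Newton polygon lies on or above the Hodge polygon.

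## 3. The conjugate filtration modulo $n$

The next proposition sharpens the finite-level part of [St]. Stienstra proves (i)⇒(ii)⇒(iii), for all $k$ simultaneously, over rings étale over $\mathbb Z[1/2][x_1,\dots,x_r]$. He leaves (ii)⇒(i) open.

**Proposition 1.** *Let $\Gamma$ be a torsion-free ring and $Y/\Gamma$ a smooth proper scheme with free Hodge cohomology. For fixed $n$ and $k$, the following are equivalent.*

- (i) *$(\mathrm O_{p,k})$ holds for all primes $p\mid n$.*
- (ii) *$(\mathrm O_{n,k})$ holds.*
- (iii) *$H^m_{dR}(Y/\Gamma)/n=C_k(n)\oplus F^{k+1}/n$ for all $m$.*

*Proof.* Condition $(\mathrm O_{n,k})$ says that all cohomology of $\Omega^k/Z_n\Omega^k$ vanishes. There is an exact sequence
$$0\to\tau_{\le k}(\Omega^\bullet/n)\to(\Omega^\bullet/\Omega^{>k})/n\to(\Omega^k/Z_n\Omega^k)[-k]\to0. \tag{1}$$
The middle term has cohomology $(H^m_{dR}/F^{k+1})/n$. This gives (ii)⇒(iii).

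Assume (iii) and let $p\mid n$. Since $C_k(n)$ maps into $C_k(p)$, the map $C_k(p)\to(H^m_{dR}/F^{k+1})/p$ is surjective. By (Q1) it is bijective, and (1) gives (i).

For (i)⇒(ii), we may take $n=p^\nu$. For $j<\nu$, the map $p^{-j}d$ identifies $Z_{p^j}\Omega^k/Z_{p^{j+1}}\Omega^k$ with a subsheaf $B'_{j+1}$ of $\Omega^{k+1}/p$. Let $Y_0$ be the reduction of $Y$ modulo $p$. We compare $B'_j$ with the iterated boundaries $B_j$ of [Il1, 0.2.2], which are defined by $B_1=d\Omega^k$ and the inverse Cartier isomorphisms
$$C^{-1}:B_j(Y_0^{(p)})\xrightarrow{\sim}B_{j+1}(Y_0)/B_1(Y_0).$$

Locally choose invertible étale coordinates $z_1,\dots,z_l$. Let $Y'$ be the étale $(\Gamma/p^\nu)[z^{\pm p^\nu}]$-scheme lifting $Y_0^{(p^\nu)}$. In the basis of logarithmic forms,
$$\Omega^\bullet_Y/p^\nu=\bigoplus_{0\le a_i<p^\nu}\mathcal O_{Y'}z^a\otimes\Big(\bigwedge\nolimits^\bullet\mathbb Z^l,\ a\wedge\Big).$$
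For $a\ne0$ write $a=p^va'$ with $p\nmid a'$. The complex with differential $a'\wedge$ is split exact over $\mathbb Z_{(p)}$. Hence $B'_j$ is the sum, over all $a\neq0$ with $v<j$, of the reductions of $\mathcal O_{Y'}z^a\otimes (a'\wedge\bigwedge^k\mathbb Z^l)$.

The operator $C^{-1}$ sends $z^a$ to $z^{pa}$ and fixes the forms $d\log z_i$. By induction, the same description holds for $B_j$, so $B'_j=B_j$.

It follows that $\Omega^k/Z_{p^\nu}\Omega^k$ is an iterated extension of sheaves $B_1(Y_0^{(p^i)})$. By the Cartier isomorphism, $B_1(Y_0)$ is a vector bundle on $Y_0^{(p)}$ whose formation commutes with base change. Its cohomology vanishes by (i). By derived base change, so does that of each $B_1(Y_0^{(p^i)})$. ∎

## 4. Two lemmas

Put $g_w=\dim\operatorname{gr}^W_wV$, and let $k$ be a cut. Every Hodge type $(a,b)$ of $V$ has $a,b\le k$ or $a,b\ge k+1$. Therefore
$$V=W_{2k}\oplus F^{k+1}V,\qquad g_{2k+1}=0,\qquad \dim W_{2k}=x_k,\qquad \sum_{w\le2k}\tfrac w2g_w=y_k. \tag{2}$$
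By symmetry of the Hodge numbers, $m-1-k$ is also a cut.

**Lemma 2.** *Let $D$ be an isocrystal with a Frobenius-stable filtration $W$ whose graded pieces have dimensions $g_w$. Assume:*

- *for $j\ge0$, the slopes of $\operatorname{gr}_{m+j}$ are those of $\operatorname{gr}_{m-j}$ increased by $j$;*
- *the Newton polygon lies on or above the Hodge polygon, with the same endpoints.*

*Then, for each cut $k$, the slopes of $W_{2k}$ have sum $y_k$ and are at most $k$, and the slopes of $D/W_{2k}$ are at least $k+1$.*

*Proof.* Write the sum of the slopes of $\operatorname{gr}_w$ as $\frac w2g_w+\epsilon_w$. The hypotheses give $\epsilon_{m+j}=\epsilon_{m-j}$ and $\sum\epsilon_w=0$.

By (2) and the polygon inequality, $\sum_{w\le2k}\epsilon_w\ge0$. The same inequality for the cut $m-1-k$ reads, by symmetry, $\sum_{w\ge2k+2}\epsilon_w\ge0$. Since $\epsilon_{2k+1}=0$, both sums vanish.

Thus $W_{2k}$ carries the $x_k$ smallest slopes, and the Newton polygon passes through $(x_k,y_k)$. It lies on or above the Hodge polygon, so its slopes are at most $k$ to the left of this point and at least $k+1$ to the right. ∎

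For $a\in\mathbb Z_{>0}^r$ and $f\in\Gamma((t))$, write $f(s^a)=f(s^{a_1},\dots,s^{a_r})$.

**Lemma 3.** *Fix $c\geq0$ and a finite set of exponents $\alpha\in\mathbb Z_{\ge-c}^r$. There is $a\in\mathbb Z^r_{>0}$ with the following property. For all $f\in(t_1\cdots t_r)^{-c}\Gamma[[t]]$ and all these $\alpha$, the coefficient of $s^{a\cdot\alpha}$ in $f(s^a)$ equals the coefficient of $t^\alpha$ in $f$.*

*Proof.* We may take $c=0$. Choose $b\ge2$ larger than all $|\alpha|$, and put $a_j=b^r+b^{j-1}$. Suppose $a\cdot\beta=a\cdot\alpha$ with $\beta\in\mathbb Z^r_{\ge0}$. Then $|\beta|b^r\le a\cdot\alpha<(|\alpha|+1)b^r$, so $|\beta|<b$. Comparing digits in base $b$ gives $\beta=\alpha$. ∎

## 5. One prime and one variable

Fix a prime $\mathfrak p$ of $O$ above $p$, with residue field $\kappa$. Put $\mathfrak o=W(\kappa)$, $L=\mathfrak o[1/p]$ and $S=\mathfrak o[[s]][1/s]$. An *arc* is a map $R\to S$ given by $t_j\mapsto s^{a_j}$ with all $a_j>0$. Fix an arc, and put $N=\sum a_jN_j$ and $\theta=s\,d/ds$.

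We use the following rings:

- $\mathcal B=\mathfrak o[[s]][1/p]$;
- $\mathcal A$, the ring of series over $L$ that converge on $|s|<1$;
- $\mathcal O_{\mathcal E}$, the $p$-adic completion of $S$, and $\mathcal E=\mathcal O_{\mathcal E}[1/p]$;
- $\mathcal E^\dagger\subset\mathcal E$, the bounded Robba ring.

Both $S$ and $\mathcal B$ are principal ideal domains, and $\mathcal A\cap\mathcal E^\dagger=\mathcal B$ inside the Robba ring. Let $\phi$ act by the Frobenius $\sigma$ on $\mathfrak o$ and by $s\mapsto s^p$. Embed $\mathcal O_{\mathcal E}$, compatibly with Frobenius, in the Witt ring $\mathbb W$ of the perfect closure of $\kappa((s))$. Put $H_S=H\otimes S$ and $\mathsf M=H\otimes\mathbb W$.

**Proposition 4.** *Let $k$ be a cut, and put $U=U_{k,S}=H_S\cap(W_{2k}\otimes L((s)))$.*

1. *The Newton polygon of $\mathsf M$ contains $(x_k,y_k)$, and $U\otimes\mathbb W=\mathsf M'$ in the notation of (Q2).*
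2. *$H_S=U\oplus F^{k+1}H_S$.*
3. *If $k-1$ is also a cut, then $U_{k,S}/U_{k-1,S}=\Lambda_a\otimes_{\mathfrak o}S$ for an $\mathfrak o$-lattice $\Lambda_a$ in $\operatorname{gr}^W_{2k}V_L$.*

### Step 1. Frobenius extends across the origin

Let $\bar H=H_S[1/p]\cap(V\otimes L[[s]])$. This is a free $\mathcal B$-module with $s$-adic completion $V\otimes L[[s]]$. It carries a logarithmic connection with residue $N$.

By étaleness, $t_j\mapsto t_j^p$ defines a Frobenius lift on the weak completion of $A\otimes_O\mathfrak o$. The arc maps this ring to $\mathcal E^\dagger$, compatibly with the lifts. By (Q3), the crystalline Frobenius $\Phi$ acts on $\bar H\otimes\mathcal E^\dagger$. By (Q4),
$$\bar H\otimes\mathcal A=V_L\otimes\mathcal A,\qquad \nabla_\theta=\theta+N. \tag{3}$$

Let $P=\sum_{i\in\mathbb Z} P_is^i$ be the matrix of $\Phi$ over the Robba ring in a basis of $V$. The relation $\nabla_\theta\Phi=p\Phi\nabla_\theta$ gives
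$$iP_i+NP_i-pP_i\sigma(N)=0.$$
The operator $Q\mapsto NQ-pQ\sigma(N)$ is nilpotent, so $P_i=0$ for $i\ne0$. Hence $\Phi$ restricts to a semilinear bijection $\Phi_0$ of $V_L$ with
$$N\Phi_0=p\Phi_0N. \tag{4}$$
The matrix $G$ of $\Phi$ in a basis of $\bar H$ is therefore invertible over both $\mathcal A$ and $\mathcal E^\dagger$. So $G\in GL(\mathcal B)$.

### Step 2. Slopes

Put $G_\nu=G\,\phi(G)\cdots\phi^{\nu-1}(G)$. For a matrix, let $v$ denote the least $p$-adic valuation of a coefficient of an entry. The Newton polygon of $\mathsf M$ has height $\lim_\nu v(\bigwedge^iG_\nu)/\nu$ at $i$. The Newton polygon of $(V_L,\Phi_0)$ is computed in the same way from $G_\nu(0)$.

Evaluation at $0$ does not decrease $v$, and it preserves $v$ on units of $\mathcal B$. Together with (Q2), this gives
$$\mathrm{Newton}(V_L)\ \ge\ \mathrm{Newton}(\mathsf M)\ \ge\ \mathrm{Hodge},$$
with equal endpoints.

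By (4), $\Phi_0$ preserves $W$, and the isomorphism $N^j:\operatorname{gr}_{m+j}\to\operatorname{gr}_{m-j}$ lowers slopes by $j$. So Lemma 2 applies to $V_L$, and all three polygons contain $(x_k,y_k)$.

### Step 3. The weight filtration is bounded

We use an argument that goes back to Dwork.

$(*)$ *Let $Q$ be a finite free $\mathcal B$-module with a $\phi$-linear operator $\Psi$ that preserves an $\mathcal O_{\mathcal E}$-lattice in $Q\otimes\mathcal E$. Let $D_0\subset Q\otimes\mathcal A$ be a finitely generated $\mathfrak o$-module with $\Psi D_0=D_0$. Then $D_0\subset Q$.*

To prove this, work in a basis of $Q$. The matrices of the powers $\Psi^\nu$ have uniformly bounded coefficients. For $u\in D_0$, write $u=\Psi^\nu u_\nu$ with $u_\nu\in D_0$. The constant vectors $u_\nu(0)$ are bounded, and
$$u\equiv\Psi^\nu(u_\nu(0))\pmod{s^{p^\nu}}.$$
So $u$ has bounded coefficients, which proves $(*)$.

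Let $u$ generate $\bigwedge^{x_k}W_{2k}$, and put $\Psi=p^{-y_k}\bigwedge^{x_k}\Phi$. Step 2 gives $\Psi u\in\mathfrak o^\times u$. By the description of the Hodge polygon in (Q2), $\Psi$ preserves $\bigwedge^{x_k}H_S\otimes\mathcal O_{\mathcal E}$. Hence $u\in\bigwedge^{x_k}\bar H$.

Therefore $U=\{h\in H_S:h\wedge u=0\}$ has rank $x_k$. It is saturated, so it is a direct summand. It follows that $U\otimes\mathcal A[1/s]=W_{2k}\otimes\mathcal A[1/s]$.

### Step 4. Oppositeness modulo $p$

The relation $\Psi u\in\mathfrak o^\times u$ now holds over $\mathcal B$. So $U\otimes\mathbb W$ is a $\Phi$-stable direct summand of rank $x_k$ whose slopes have sum $y_k$. It must equal $\mathsf M'$, which proves assertion 1.

By (Q2), in $\mathsf M/p$ we have
$$C_k(p)=\mathsf M'/p,\qquad F^{k+1}/p=\mathsf M''/p. \tag{5}$$
Thus the determinant of $U\to H_S/F^{k+1}$ is nonzero modulo the maximal ideal $pS$.

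### Step 5. Oppositeness on the punctured disc

By Weierstrass preparation, every other maximal ideal of $S$ comes from a point $z\in\overline{\mathbb Q}_p$ with $0<|z|<1$. Identify $H^m_{dR}(X_z)\otimes\mathbb C_p$ with $V_{\mathbb C_p}$ by (3). To prove assertion 2, it remains to show that $W_{2k}\cap F_z^{k+1}=0$.

Let $E/S$ be the Tate curve with parameter $s$. Its $H^1_{dR}$ has a basis $f_0,f_1$ with $\nabla_\theta f_0=0$ and $\nabla_\theta f_1=f_0$ [Ka2, Appendix 1]. The module $D_E=H^1_{HK}(E_z)$ has slopes $0$ and $1$, and $N_{HK}\ne0$ on it. So its only $(\varphi,N_{HK})$-stable line has slope $0$.

Put $D_X=H^m_{HK}(X_z)$ and $D=D_X\oplus D_E$. Let $T$ be the dagger circle $|s|=|z|$ over $\mathbb C_p$. On $T$, the connection on $H_S\oplus H^1_{dR}(E)$ has the form $\theta+\mathbf N$. Here $\mathbf N$ is a constant, nonzero, nilpotent operator that restricts to $N$ on $V$. We regard it as an endomorphism of $D\otimes\mathbb C_p$.

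Expanding in Laurent series as in Step 1 shows that the horizontal endomorphisms over $T$ are the constant matrices commuting with $\mathbf N$. Call this algebra $Z$.

**Claim.** *$Z=Z_0\otimes\mathbb C_p$ for a $(\varphi,N_{HK})$-submodule $Z_0\subset\operatorname{End}(D)$.*

Let $Y/S$ be a product of two factors, each equal to $X_S$ or $E$, and let $Y_T$ be the associated dagger variety over $T$. Consider the exact sequence
$$0\to\Omega^1_T\otimes\Omega^{\bullet-1}_{Y_T/T}\to\Omega^\bullet_{Y_T}\to\Omega^\bullet_{Y_T/T}\to0 .$$
By relative GAGA, the last term has cohomology $H^*_{dR}(Y/S)\otimes\mathcal O(T)$. The connecting map is the Gauss–Manin connection. So the image of $H^*_{dR}(Y_T)\to H^*_{dR}(Y_z)$ consists exactly of the values at $z$ of the horizontal sections over $T$.

By (Q5), this image is the $\mathbb C_p$-span of the image of $H^*_{HK}(Y_T)\to H^*_{HK}(Y_z)$. The latter is a $(\varphi,N_{HK})$-submodule.

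By the Künneth formula and Poincaré duality, each of the four blocks of $\operatorname{End}(H_S\oplus H^1_{dR}(E))$ is a horizontal direct summand of the cohomology of such a $Y$. At $z$, these identifications respect the Hyodo–Kato structures up to Tate twists, and twists do not change the set of submodules. Finally, $Z$ is the direct sum of its four blocks. This proves the claim.

Now $Z_0=Z\cap\operatorname{End}(D)$ is an algebra. Let $J$ be the nilradical of its centre. The centre of $Z$ is $\mathbb C_p[\mathbf N]$, so
$$J\otimes\mathbb C_p=\mathbf N\,\mathbb C_p[\mathbf N].$$
Conjugation by $\varphi$ is an automorphism of $Z_0$, and $[N_{HK},-]$ is a derivation of $Z_0$. In characteristic zero, both preserve $J$.

Hence $J^iD$ and $\{x\in D:J^ix=0\}$ are $(\varphi,N_{HK})$-submodules. Their $\mathbb C_p$-spans are the image and the kernel of $\mathbf N^i$. The monodromy filtration is built from these by sums and intersections. Therefore $W$ descends to a filtration of $D_X$ by $(\varphi,N_{HK})$-submodules.

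The space $J/J^2$ is a line. Choose $\xi\in J\setminus J^2$. Then $\xi$ is $\mathbf N$ times a unit of $\mathbb C_p[\mathbf N]$, and
$$\varphi\xi\varphi^{-1}\equiv c\,\xi\pmod{J^2}\qquad\text{for some }c\in(\mathbb Q_p^{nr})^\times .$$
On $D_E$ the ideal $J^2$ acts as zero, and $\xi$ maps the quotient of slope $1$ isomorphically onto the stable line of slope $0$. So $v(c)=-1$.

On $D_X$, the isomorphism $\xi^j:\operatorname{gr}_{m+j}\to\operatorname{gr}_{m-j}$ satisfies $\varphi\xi^j=c^j\xi^j\varphi$, because $J^{j+1}W_{m+j}\subset W_{m-j-2}$. It therefore lowers slopes by $j$.

By (Q5), Lemma 2 now applies to $D_X$, so the slopes of $W_{2k}D_X$ have sum $y_k$. By weak admissibility, the Hodge weights of this submodule have sum at most $y_k$. There are $x_k$ of them, and the weight $i$ occurs at most $h^i$ times. Hence none exceeds $k$. This says that $W_{2k}\cap F_z^{k+1}=0$, and proves assertion 2.

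### Step 6. The graded piece

Suppose $k-1$ is also a cut, and put $Q_S=U_{k,S}/U_{k-1,S}$ and $\Psi=p^{-k}\Phi$. Applying (Q2) at both cuts shows that $\Psi$ is bijective on $Q_S\otimes\mathbb W$. By Lemma 2, $\Psi$ has slope $0$ on $\operatorname{gr}_{2k}V_L$, so it is bijective on some lattice there.

Apply $(*)$ to the free $\mathcal B$-module
$$(\bar H\cap U_{k,S}[1/p])/(\bar H\cap U_{k-1,S}[1/p]).$$
We obtain $\operatorname{gr}_{2k}V_L\subset Q_S[1/p]$. Thus $\Lambda_a=Q_S\cap\operatorname{gr}_{2k}V_L$ is a $\Psi$-stable lattice, and $\Lambda_a/p$ injects into $Q_S/p$.

The operator $\Psi$ is injective on the finite set $\Lambda_a/p$, so some power $\Psi^\nu$ is the identity on it. Suppose a $\kappa$-basis of $\Lambda_a/p$ were linearly dependent over $\kappa((s))$. Take a shortest relation, with one coefficient equal to $1$. Applying $\Psi^\nu$ and subtracting shows that all its coefficients satisfy $c^{p^\nu}=c$. They then lie in $\kappa$, a contradiction.

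So $\Lambda_a\otimes S\to Q_S$ is bijective modulo $p$. It is also bijective at every point of the punctured disc, by Step 3. Hence it is bijective, and Proposition 4 is proved. ∎

## 6. Proof of Theorem A

**Part 1.** By (2) and Nakayama's lemma, $W_{2k}\otimes K[[t]]$ is a complement to $F^{k+1}$. Let $\pi$ be the projector onto it along $F^{k+1}$, written as a matrix over $K((t))$ in a basis of $H$.

By Proposition 4(2), the matrix $\pi(s^a)$ has $\mathfrak p$-integral coefficients for every $a$ and every $\mathfrak p$. By Lemma 3, all coefficients of $\pi$ lie in $O$. So $\pi$ acts on $H_R$, with image $U_k$ and kernel $F^{k+1}H_R$. In particular, $U_k\otimes S=U_{k,S}$ along every arc.

**Part 2.** There is nothing to prove if $p\mid M$. Otherwise, by functoriality and (5), every element of $(1-\pi)C_k(p)$ vanishes along every arc at every prime above $p$. By Lemma 3 it is zero. So $C_k(p)\subset U_k/p$. Both are direct summands of rank $x_k$, by (Q1) and Part 1, so they are equal.

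**Part 3.** By Parts 1 and 2, condition (iii) of Proposition 1 holds for $X_R$ modulo every prime. Hence $(\mathrm O_{n,k})$ holds for all $n$, and $C_k(n)$ is a complement to $F^{k+1}/n$. By (5), the same is true for $X_{\mathbb W}$ along any arc.

The submodules $C_k(p^\nu)\subset \mathsf M/p^\nu$ are therefore compatible direct summands. Their limit is a direct summand $C\subset \mathsf M$ with $C/p=\mathsf M'/p$.

The module $C$ is $\Phi$-stable. Indeed, by the crystalline comparison, Frobenius acts on $\Omega^\bullet_{X_{\mathbb W}/\mathbb W}/p^\nu$ in the derived category of Zariski sheaves, and so it respects $\tau_{\le k}$.

Thus $C$ is the graph of a $\Phi$-equivariant map $\mathsf M'\to \mathsf M''$. These crystals have no slope in common, so $C=\mathsf M'$.

Return to $X_R$. Since $S/p^\nu\to\mathbb W/p^\nu$ is injective, $(1-\pi)C_k(p^\nu)$ vanishes along every arc. By Lemma 3, $C_k(p^\nu)\subset U_k/p^\nu$. Both are complements to $F^{k+1}/p^\nu$, so they are equal. The Chinese remainder theorem gives the result for all $n$.

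**Part 4.** The module $Q=U_k/U_{k-1}\cong F^k/F^{k+1}$ is free over $R$ of rank $h=h^k$. Let $Y\in GL_h(K((t)))$ express a basis of $\operatorname{gr}_{2k}V$ in a basis of $Q$. Write
$$\det Y=c\,t^\beta f,\qquad c\in K^\times,\quad f\in K[[t]],\quad f(0)=1.$$

Let $\Lambda^{(b)}$ be the set of $v\in K^h$ such that all coefficients of $Yv$ in total degree at most $b$ lie in $O$. For large $b$, these sets form a decreasing chain of $O$-lattices.

Given $b$ and $\mathfrak p$, choose $a$ by Lemma 3 so that the arc detects these finitely many coefficients. Then $\Lambda_a\subset\Lambda^{(b)}\otimes\mathfrak o$. Proposition 4(3) gives $\det\Lambda_a=c^{-1}\mathfrak o$. Hence $\det\Lambda^{(b)}\supset c^{-1}O$ for all large $b$, and the chain stabilizes.

Its limit is the module $\Lambda_k$ of horizontal sections of $Q$. We have
$$\det\Lambda_k\supset c^{-1}O\qquad\text{and}\qquad c\,t^\beta f\cdot\det\Lambda_k\subset R.$$
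So $\det\Lambda_k=c^{-1}O$ and $f\in O[[t]]^\times$. Therefore $\Lambda_k$ is free, and $\Lambda_k\otimes R=Q$.

Finally, let $\Phi$ be the crystalline Frobenius over the $p$-adic completion $\hat R$, for the lift $\phi(t_j)=t_j^p$. It preserves $U_k\otimes\hat R$ and $U_{k-1}\otimes \hat R$. This follows from Proposition 4(1) and from Lemma 3, applied modulo each $p^\nu$.

Being horizontal, $\Phi$ has a constant matrix in a basis of $\Lambda_k$. By Step 6, this matrix is $p^k$ times an invertible matrix. ∎

## 7. Proofs of the corollaries

At a large complex structure limit, $W_0$ has type $(0,0)$ and exhausts $h^0=1$. So $0$ is a cut. Then $\operatorname{gr}_2^W$ has type $(1,1)$ and exhausts $h^1=r$. So $1$ is a cut.

**Proof of Corollary B.** For threefolds, $2$ is also a cut of $H^3$, by symmetry. If $h^{1,0}=h^{2,0}=0$, every other degree contains only types $(i,i)$. So the limit is Hodge–Tate in every degree.

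Now consider any family with Hodge–Tate limit in every degree. By Proposition 1 and (Q1), the non-ordinary locus in $\operatorname{Spec}A/p$ is the union of the zero loci of the determinants of the maps $C_k(p)\to(H/F^{k+1})/p$. By Theorem A, these determinants are units in $R/p$. This proves the assertion about the ordinary limit set. Theorem A also gives $C_\bullet(n)=U_\bullet/n$ and the decomposition of $H_R$.

Lift $\Lambda_k$ to $U_k\cap F^k$. By horizontality and Griffiths transversality, $\nabla$ maps these lifts into $(U_{k-1}\cap F^{k-1})\otimes\Omega^1$. The lifts of bases of the $\Lambda_k$ form a basis of $H_R$ and also of $V\otimes K[[t]]$. So the entries of $\eta_j$ lie in $R\cap K[[t]]=O[[t]]$. ∎

**Proof of Corollary C(1).** Here $W_0\ne0$, so $0$ and $d-1$ are cuts. Trivially, $-1$ and $d$ are cuts too. Choose generators $e_0$ of $\Lambda_0$ and $e_d$ of $\Lambda_d$.

The cup product induces Serre duality between $U_0\cong H^d(\mathcal O)$ and $H_R/U_{d-1}\cong R\omega$. It is horizontal, so we may scale $e_0$ to get $\langle e_d,e_0\rangle=1$. Then $\omega=\varpi e_d$ in the quotient, where $\varpi=\langle\omega,e_0\rangle\in R^\times$ is the holomorphic period. Its leading coefficient is a unit of $O$, which we scale to $1$.

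Let $K=\mathbb Q$, and write $\Phi e_0=\alpha e_0$ and $\Phi e_d=p^d\alpha'e_d$. As in [Vo, §3.4], duality gives $\alpha\alpha'=1$, and (4) gives $\alpha=\alpha'$. So $\alpha=\pm1$.

The basis of $H^d(\mathcal O)$ dual to $\omega$ is $\varpi^{-1}e_0$. Modulo $p$, Frobenius multiplies it by $\alpha\varpi^{1-p}$. This multiplier is by definition $\mathrm{HW}_p(\omega)$. ∎

**Proof of Corollary C(2).** Take $e_0$ to generate $\Lambda_0$, and lift $\Lambda_1$ to $U_1\cap F^1$. By the choice of $e$, the section $\lambda_j=e(v_j+\tau_je_0)$ lies in $\Lambda_1$. It satisfies $\nabla\lambda_j=e\,d\log q_j\otimes e_0$.

Fix $p\nmid M$. Since $\Phi F^1\subset pH_{\hat R}$, Theorem A(4) gives
$$\Phi e_0=\alpha e_0,\qquad \Phi\lambda_j=p(\mu_j+g_je_0),$$
with $\alpha\in(O\otimes\mathbb Z_p)^\times$, $\mu_j\in\Lambda_1\otimes\mathbb Z_p$ and $g_j\in\hat R$.

Compare the constant coefficients of the forms $dt_i/t_i$ in the identity $\nabla\Phi\lambda_j=\Phi\nabla\lambda_j$. This gives $N_i\mu_j=\alpha e\delta_{ij}e_0$, so $\mu_j=\alpha\lambda_j$. The remaining terms give
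$$d\big(p^{-1}\phi(e\tau_j)-e\tau_j\big)=\alpha^{-1}dg_j .$$
Hence $\phi(e\tau_j)-pe\tau_j$ has all its coefficients in $p(O\otimes\mathbb Z_p)$, and it has no constant term.

We have $p^i/i!\in p\mathbb Z_p$ for all $i\ge1$, also when $p=2$. Therefore $P=\exp(e\tau_j)$ satisfies $\phi(P)/P^p\equiv1\pmod p$. By the Dieudonné–Dwork lemma, $P$ is $p$-integral. This holds for all $p\nmid M$, so $q_j^e=t_j^eP\in O[[t]]$.

In bases of $\Lambda_1$ and $\Lambda_0$ and the forms $dt_j/t_j$, the Kodaira–Spencer matrix has entries in $O[[t]]$. Its constant term is $(N_j)_j$. If this matrix is invertible over $R$, its determinant is a unit of $R$ with nonzero constant term, hence a unit of $O[[t]]$. The $N_j$ then form a basis of $\operatorname{Hom}(\Lambda_1,\Lambda_0)$, so $e=1$ is allowed. ∎
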